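# Parallel Peeling and Belief Propagation Near Capacity

Claude

*Autonomous unpublished manuscript*

## Abstract

Peeling is belief propagation for erasures, and both algorithms slow down near the information-theoretic limit. Khandekar and McEliece conjectured in 2001 that, at gap $\varepsilon$ to capacity, suitable sparse-graph codes can be decoded in about $1/\varepsilon$ rounds and with about $\frac1\varepsilon\log\frac1\varepsilon$ operations per bit. For every binary-input memoryless symmetric channel, we construct low-density parity-check codes that belief propagation decodes in $\varepsilon^{-1-o(1)}$ parallel rounds. A second construction attains the conjectured $O(\frac1\varepsilon\log\frac1\varepsilon)$ operations per bit. The exponent of the round bound is optimal: on the erasure channel, every locally tree-like graph needs $\Omega(1/\varepsilon)$ rounds, whatever its structure. For peeling itself we obtain matching bounds. The best locally tree-like scheme that hashes $n$ keys into $(1+\varepsilon)n$ cells, with $r$ cells per key, takes $\Theta(1/\varepsilon+\log\log n/\log r+\log^* n)$ rounds.

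## 1 Introduction

Take a hypergraph and, in each round, delete every edge that contains a vertex of degree one. This *parallel peeling process* lists the contents of an invertible Bloom lookup table (IBLT) [GM], where edges are keys and vertices are cells. It also decodes a low-density parity-check (LDPC) code on the erasure channel [LMSS], where edges are erased bits and vertices are checks. Its extension to noisy channels is belief propagation (BP).

Jiang, Mitzenmacher and Thaler [JMT] counted the rounds on uniform random hypergraphs. Below the peeling threshold the count is of order $\log\log n$, plus the inverse square root of the distance to the threshold. That threshold, however, is at most about $0.818$ edges per vertex. Better designs approach the limit of one edge per vertex [LMSS, Wa]. More generally, BP can approach the capacity of every binary-input memoryless symmetric (BMS) channel [KRU]. Our question is the following: if the graph may be designed freely, how many rounds does it take to decode within $\varepsilon$ of the limit?

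Khandekar and McEliece [KM] proposed an answer; we follow its formulation in [SW]. For suitably designed ensembles on a large class of channels, the number of rounds should scale as $1/\varepsilon$, and the work per bit as $\frac1\varepsilon\log\frac1\varepsilon$. To our knowledge, neither upper bound was known on any BMS channel other than the erasure channel.

We prove the round bound on every BMS channel up to a factor $\varepsilon^{-o(1)}$ (Theorem 1). We prove the work bound exactly as conjectured, using a different ensemble and a schedule that skips unnecessary updates (Theorem 2). Like the conjecture, both results concern the limit of large block length.

We also show that on the erasure channel no locally tree-like graph can beat order $1/\varepsilon$ rounds, even with untransmitted auxiliary bits (Theorem 3). Finally, we return to IBLTs and determine the optimal number of rounds up to a constant factor, as a function of the space and the edge size (Theorem 4).

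The closest earlier upper bounds come from spatial coupling. Kudekar, Richardson and Urbanke [KRU] proved that coupled chains achieve capacity under BP, but the scaling $O(1/\varepsilon)$ of the number of rounds remained a conjecture [KRI]. A chain needs length of order $1/\varepsilon$ to pay for its ends, and its decoding wave is expected to move at speed of order $\varepsilon$ (see [AST, EM] on the wave speed). This suggests $\varepsilon^{-2}$ rounds. Theorem 1 overcomes this obstacle by making the ends of a short chain almost free.

For lower bounds, Sason and Wiechman [SW] proved $\Omega(1/\varepsilon)$ on the erasure channel for three standard families of ensembles, assuming a non-vanishing fraction of degree-two variables. Bounds for arbitrary codes and decoders are only logarithmic in $1/\varepsilon$ [SG]. For IBLTs, Goodrich, Kitagawa and Mitzenmacher [GKM] obtain constantly many rounds with superlinear space. Klausen, Pagh and Walzer [KPW] obtain nearly optimal space with linear decoding time.

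Several of our tools have precedents. One-sided coupling with long memory appears in anytime codes [DRTS], and windowed and selective schedules appear in [ISUW, HPLFC]. Our rate calculation uses the Bethe potential, as in [KYMP]. Our recursion is inspired by polar codes with large kernels [GRY]: freeze the checks whose values are unpredictable, omit those whose values are already known, and recurse on the rest.

**Paper Outline.** Section 2 introduces triangular blocks and their conservation law. Section 3 proves the bound on rounds, and Section 4 the bound on work. Section 5 proves the lower bound. Section 6 states the trade-off for IBLTs, which is proved in Appendix A. Section 7 lists what remains open.

## 2 Preliminaries

A Tanner graph joins $n$ variables (code bits) to $m$ parity checks, and defines a code of rate at least $1-m/n$. Fix a BMS channel $W$ of capacity $C\in(0,1)$, and put $h=1-C$. Constants may depend on $W$, and $\varepsilon$ is sufficiently small.

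An *ensemble* is a random model of Tanner graphs. Statements about BP refer to the limit $n\to\infty$ with the ensemble and the schedule fixed. In this limit neighborhoods are trees, and each message is described by a BMS channel. This description is known as density evolution [RU].

**Messages.** For a BMS channel $\mathsf a$ with log-likelihood ratio $\lambda$, put $\tau=\tanh(\lambda/2)$ and define
$$M_k(\mathsf a)=E\,\tau^{2k},\qquad B(\mathsf a)=E\sqrt{1-\tau^2}.$$
Let $H(\mathsf a)$ be the entropy of a uniform input given the output, and let $I=1-H$. Thus $H(W)=h$. Write $\otimes$ and $\boxtimes$ for combining independent messages at a variable and at a check, respectively. Set $\gamma_k=1/(2k(2k-1)\ln2)$, so that $\sum_{k\ge1}\gamma_k=1$. We use the following standard facts [RU, KRU, KYMP]:
$$I=\sum_k\gamma_kM_k,\qquad M_k(\mathsf a\boxtimes\mathsf b)=M_k(\mathsf a)M_k(\mathsf b),\qquad B(\mathsf a\otimes\mathsf b)=B(\mathsf a)B(\mathsf b),\tag{2.1}$$
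$$J(\mathsf a,\mathsf b):=H(\mathsf a)-H(\mathsf a\otimes\mathsf b)=\sum_k\gamma_k\,(1-M_k(\mathsf a))\,M_k(\mathsf b),\tag{2.2}$$
$$B^2\le1-M_1\le H\le B.\tag{2.3}$$
In particular $I\le M_1\le2(1-B)$, and $M_1\ge1/2$ implies $I\ge0.36$.

A message *improves* from $\mathsf a$ to $\mathsf a'$ if $\mathsf a$ is a degraded version of $\mathsf a'$. Both operations respect this order. By (2.1) and (2.2) they also satisfy a *contraction rule*: improving one argument lowers the entropy of the result by at most the drop in that argument's entropy.

Improvement raises the mean of every convex function of $\tau$. The function $\gamma_k\tau^{2k}-\gamma_{k+1}\tau^{2k+2}$ is convex, so $\gamma_k(M_k(\mathsf a')-M_k(\mathsf a))$ is nonincreasing in $k$. Hence
$$0\le\gamma_k\,(M_k(\mathsf a')-M_k(\mathsf a))\le\frac{H(\mathsf a)-H(\mathsf a')}{k}.\tag{2.4}$$

**Schedules.** Each check *stores* the messages it last sent, which initially carry no information. Variables always compute their messages from the stored ones. The *fresh* messages of a check are those it would send now. An *update* replaces stored messages by fresh ones, and a *round* updates all of them. By induction, stored messages only improve and are never better than fresh ones. Likewise, $t$ rounds do at least as well as any $t$ steps that each update only some messages.

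**Triangular blocks.** A triangular block of length $L$ has $NL$ variables, with independent uniform positions in $[0,L]$. Each check $a$ also has a position $s_a$. It contains each variable to its left independently with probability $1/N$. The *mass* $\nu$ of a set of checks is its size divided by $N$. Mass will always have a bounded density on $[0,L]$.

Let $\mathsf w$ describe what a variable knows from outside the block, and let $\tilde{\mathsf y}_a$ be the message stored by check $a$. As $N\to\infty$, the neighbors of each node form a Poisson process. A variable at $s$ therefore sends $\mathsf x(s)=\mathsf w\otimes\mathsf e(s)$, where $\mathsf e(s)$ combines a Poisson sample of the stored messages to its right. A check at $s$ combines a Poisson sample of the variable messages to its left into a message $\mathsf y(s)$. By (2.1),
$$B(\mathsf e(s))=\exp\Big(-\int_{s_a>s}(1-B(\tilde{\mathsf y}_a))\,d\nu\Big),\qquad M_k(\mathsf y(s))=\exp\Big(-\int_0^s(1-M_k(\mathsf x(u)))\,du\Big).\tag{2.5}$$
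The message $\mathsf x(s)$ gets worse as $s$ grows. So $-\ln M_1(\mathsf y(s))$ is convex and nondecreasing.

The following conservation law says that one quantity governs the entropies on both sides of the graph.

**Lemma 1.** *For $0\le s\le t\le L$,*
$$H(\mathsf x(t))-H(\mathsf x(s))=\int_{s<s_a<t}J(\mathsf x(s_a),\tilde{\mathsf y}_a)\,d\nu,\qquad \frac{d}{ds}H(\mathsf y(s))=J(\mathsf x(s),\mathsf y(s)).$$

*Proof.* Moving a variable to the left past checks of mass $d\nu$ gives it one more neighbor $a$ with probability $d\nu$, to first order. This lowers its entropy by $J(\mathsf x(s_a),\tilde{\mathsf y}_a)$. For the second identity, differentiate (2.5) and use (2.1) and (2.2). ∎

The next lemma shows that it suffices to make the error polynomially small in $\varepsilon$.

**Lemma 2.** *Suppose a schedule brings the average of $B$ over the posteriors of all bits down to $\varepsilon^2/400$. Then, with at most $\varepsilon n/4$ further checks and $3n$ further edges, any bit error probability $\pi<1/4$ is reached after $O(\log\log(1/\pi))$ updates of the new checks.*

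*Proof.* Put each bit in three random new checks of degree $k=\lceil12/\varepsilon\rceil$. Let $\beta_t$ be the value of $B$ for the messages entering these checks after $t$ updates. Since $B(\mathsf a\boxtimes\mathsf b)\le B(\mathsf a)+B(\mathsf b)$, we have $\beta_{t+1}\le(k\beta_t)^2$. As $k^2\beta_0\le1/2$, this gives $\beta_t\le2^{-2^t}$. The error probability is at most $\beta_t$. ∎

## 3 Rounds Near Capacity

This section proves our main result.

**Theorem 1.** *For every BMS channel of capacity $C\in(0,1)$ and every small $\varepsilon>0$, there is an LDPC ensemble of rate at least $C-\varepsilon$, with $\varepsilon^{-o(1)}$ edges per bit, on which BP reaches any bit error probability $\pi<1/4$ within*
$$\frac1\varepsilon\exp\Big(O\big(\sqrt{\log(1/\varepsilon)\log\log(1/\varepsilon)}\big)\Big)+O(\log\log(1/\pi))$$
*rounds.*

### 3.1 The High-Level Argument

A triangular block is decoded from left to right by a narrow front. Its ends waste about $1/L$ of the rate, and moving the front at speed $v$ wastes about $v$. To finish in nearly $1/\varepsilon$ rounds, we need $L=\varepsilon^{-o(1)}$ and almost no waste at the ends.

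A check wastes almost nothing if its value is unpredictable when it is introduced and its stored messages afterwards stay nearly fresh. We therefore add checks in thin layers while following density evolution. Behind the front, new checks are unnecessary. Ahead of it, they are unpredictable. At the front they are partly predictable, so we give each of them some private *gate bits*, which keep it silent. The gate bits are decoded by smaller blocks, built in the same way. As they become known, the checks gradually take effect.

The danger is feedback. Progress in a block helps its gate bits, which in turn help the block, and an avalanche would leave many messages stale. We prevent this by letting the density of checks decrease from left to right. Lemma 1 then limits the response of a block to any change in its inputs.

Ignore for the moment polylogarithmic factors per level and fixed powers of $L$. Depth $j$ of the recursion has $L^j$ blocks, holding an $L^{-j}$ fraction of the bits. If the total depth is $d$, we let their messages be stale by $L^{j-d}$. Each depth then wastes $L^{-d}$ of the rate and uses $L^d$ rounds.

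### 3.2 Completing the Argument

#### 3.2.1 The Construction

Set
$$D=\lceil\ln^2(1/\varepsilon)\rceil,\qquad d=1+\Big\lceil\sqrt{\ln(1/\varepsilon)/\ln\ln(1/\varepsilon)}\Big\rceil,\qquad L=D^{12}\varepsilon^{-1/(d-1)},$$
$$P=D^3,\qquad Q=16LP,\qquad\delta=\frac1{16QP^2},\qquad\eta_j=Q^{j-d}\quad(0\le j\le d).$$
We write $\xi$ for any term of absolute value at most $L^{O(1)}e^{-h^2D}$. Such terms are smaller than every fixed power of $\varepsilon$, whereas $\eta_0\ge\varepsilon^{O(1)}$.

Every block has length $L$. Its *front* $z$ is the largest position with $B(\mathsf e(z))\le e^{-2D}$, or $0$ if there is none. The front only moves to the right.

For a check $a$, let $\mathsf g_a$ be the $\boxtimes$-combination of the messages from its gate bits. This is the perfect channel if $a$ has none. The fresh message from $a$ into its block is $\mathsf g_a\boxtimes\mathsf y(s_a)$. The *lag* of the block is
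$$R=\int\big[H(\tilde{\mathsf y}_a)-H(\mathsf g_a\boxtimes\mathsf y(s_a))\big]\,d\nu.$$

We build the code by calling the following procedure on one block of depth $0$ that has no checks yet.

**Build** (a block of depth $j$):

1. Set $\theta=e^{-D}$. Add checks of density $\theta e^{-s/L}$ on $[0,L]$, call them *old*, and relax.
2. While $\theta<e^D$, do the following.
   - (a) Add a *new layer* of checks, of density $\delta\theta e^{-s/L}$ on $[z,L]$. Its *window* is $[z,\,z+P/\max(1,\theta)]$. If $j<d$, each new check in the window also gets $D$ gate bits. These are new code bits that so far belong only to that check. Relax.
   - (b) If $j<d$, do the following for $i=1,\dots,D$ in turn. Take the $i$th gate bit of every check in the window of the new layer, and add equally many new bits. Make these the variables of a block of depth $j+1$, and call Build on it.
   - (c) Declare the layer old, and multiply $\theta$ by $1+\delta$.

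A block is *active* while its call is in progress, and *finished* afterwards. At most one block of each depth is active. To *relax* is to repeat the following step as long as possible: choose an active block whose lag exceeds $\eta_j$, where $j$ is its depth, and update the messages from its checks into the block.

The message from a check to a gate bit is kept fresh while the block of that bit is active. It carries no information before then, and is left unchanged afterwards. After an update, the messages to gate bits can be refreshed in order of increasing depth. So an update takes at most $d+1$ steps in all.

All bits are transmitted over $W$. At least half the variables of a block receive only $W$ from outside, so $H(\mathsf w)\ge h/2$ at all times. Every decision above depends only on density evolution, so the procedure defines a fixed ensemble.

For the analysis, we carry out each update continuously, through mixtures of the old and new stored messages. Stored messages still only improve, and are never better than fresh ones.

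#### 3.2.2 Preliminary Lemmas

A block receives at most $3D/\delta$ layers, and always $\theta\le2e^D$. On $[z,L]$, its old checks have density exactly $\rho(s)=\theta e^{-s/L}$. We maintain two invariants, which we verify after Lemma 3.

- **(I1)** The checks of each block have total mass at most $70DL$.
- **(I2)** Each finished block has $\int_0^LH(\mathsf e(s))\,ds\le Le^{-D}$.

By (I2), every old check has $H(\mathsf g_a)\le De^{-D}$, and its $\mathsf g_a$ no longer changes.

Consider one active block at two moments of the same relaxation. The moments may coincide. Unprimed quantities, including $z$, refer to the first moment, and primed ones to the second. We write $\Delta$ for the decrease between them. Define
$$G=\int_z^L\rho(s)H(\mathsf y(s))\,ds,\qquad A=\int\Delta H(\tilde{\mathsf y}_a)\,d\nu,\qquad u=\max\{A,\,R',\,\Delta G,\,\Delta H(\mathsf w)\}.$$
The same $z$ is used in $G$ and $G'$. Let $\bar{\mathsf e}$ be the average of $\mathsf e(s)$ over $[0,L]$. Let $\mathsf g$ be the common value of $\mathsf g_a$ for the gated checks of the new layer. If there are none, put $\Delta H(\mathsf g)=0$.

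**Lemma 3.** *If $R\le2$, then:*

1. *If $\theta\ge22$, then $L-z\le50D/\theta$.*
2. *$M_1(\mathsf y'(s))\le e^{-D}$ whenever $s\ge z+P(1+\Delta G)/\max(1,\theta)$.*
3. *$u\le2L\big(R+\Delta H(\mathsf w)+\delta P\,\Delta H(\mathsf g)\big)+\xi$.*
4. *$\Delta H(\bar{\mathsf e})\le2Pu/L+\xi$, and $\Delta H(\mathsf y(s))\le2Pu+\xi$ for $s\le z+P$.*

*Proof.* For $s\le z$ we have $H(\mathsf y(s))\le Le^{-2D}$. Multiply the second identity of Lemma 1 by $\rho$, and integrate by parts over $[z,L]$, using $d\rho/ds=-\rho/L$. Comparing with the first identity, and using $\mathsf x(L)=\mathsf w$, we obtain at both moments
$$H(\mathsf x(z))+\rho(L)H(\mathsf y(L))+\frac GL=H(\mathsf w)-S+E+\xi.\tag{3.1}$$
Here, with both integrals over checks to the right of $z$,
$$S=\int_{\rm new}J(\mathsf x,\tilde{\mathsf y}_a)\,d\nu,\qquad E=\int_{\rm old}\big[J(\mathsf x,\mathsf y)-J(\mathsf x,\tilde{\mathsf y}_a)\big]\,d\nu.$$
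Split $R$ and $A$ into the contributions of old and new checks. Then $S\ge0$ and $0\le E\le R_{\rm old}+\xi$.

*Part 2.* First suppose $\theta\le h/8$. The density of checks is at most $2\theta$, so Lemma 1 gives
$$H(\mathsf x'(0))\ge H(\mathsf w')-2\theta\ge h/4.$$
By (2.3) and (2.5), $M_1(\mathsf y'(s))\le e^{-h^2s/16}$, which suffices.

Now suppose $\theta>h/8$. Let $[z,z+\ell]$ be the part of $[z,L]$ where $M_1(\mathsf y')\ge1/2$. On this interval $I(\mathsf y')\ge1/3$ and $\rho\ge\theta/e$. The definition of $z$ gives $B(\mathsf e(z))\ge e^{-2D}$. Hence, by (2.5),
$$4D\ge\int_{s_a>z}I(\tilde{\mathsf y}_a)\,d\nu\ge\frac{\theta\ell}{3e}-\Delta G-R-\xi,$$
and so
$$\ell\le50D(1+\Delta G)/\theta.\tag{3.2}$$
The convex function $-\ln M_1(\mathsf y'(s))$ is below $0.1$ at $z$. Unless $z+\ell=L$, it equals $\ln2$ at $z+\ell$. It is therefore at least $D$ at every position from $z+2D\ell$ on. Together with (3.2), this proves part 2.

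*Part 1.* By (3.1), $\rho(L)H(\mathsf y(L))\le4$. If $\theta\ge22$, this gives $M_1(\mathsf y(L))\ge1/2$. Apply (3.2) with the two moments equal, so that $\ell=L-z$.

*Part 3.* Gated new checks have mass at most $\delta P$. Applying the contraction rule to the fresh messages gives
$$A_{\rm old}+R'_{\rm old}\le R_{\rm old}+\Delta G+\xi,\qquad A_{\rm new}+R'_{\rm new}\le R_{\rm new}+\delta\,\Delta G+\delta P\,\Delta H(\mathsf g)+\xi.\tag{3.3}$$
Improving $\mathsf x$ only lowers $J$, so $S'-S\le A_{\rm new}$. All three terms on the left of (3.1) decrease with time, and $E'\ge0$. Subtracting the two instances of (3.1) therefore gives
$$\Delta G/L\le\Delta H(\mathsf w)+A_{\rm new}+R_{\rm old}+\xi.$$
By (3.3),
$$(1/L-\delta)\,\Delta G\le R+\Delta H(\mathsf w)+\delta P\,\Delta H(\mathsf g)+\xi.$$
Since $\delta L\le1/10$, this inequality and (3.3) prove part 3.

*Part 4.* The contraction rule gives $\Delta H(\mathsf e(s))\le\min(1,A)$. To the left of $z$, this decrease is at most $e^{-2D}$. To the right of $z+P(1+\Delta G)$, it is at most $\xi$, by part 2 and (I1). Thus
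$$L\,\Delta H(\bar{\mathsf e})\le P(1+\Delta G)\min(1,A)+\xi\le P(A+\Delta G)+\xi.$$
For $s\le z+P$, the contraction rule also gives
$$\Delta H(\mathsf y(s))\le\int_0^s\Delta H(\mathsf x(t))\,dt\le P(\Delta H(\mathsf w)+A)+\xi.\qquad∎$$

The invariants now follow by induction along the procedure. Just before a layer is added, the lag is at most $1$. By part 1, the layer has mass at most $22\delta L$, which gives (I1). When a block finishes, part 1 gives $L-z\le50De^{-D}$, which gives (I2).

Define the *initial information* of a check to be $I(\mathsf g_a\boxtimes\mathsf y(s_a))$ at the moment it is added. We bound it in each case.

- A gated check has initial information at most $M_1(W)^D\le e^{-h^2D}$.
- A check beyond the window has initial information at most $e^{-D}$, by part 2.
- The checks of step 1 have mass at most $Le^{-D}$.
- The remaining checks lie in windows at depth $d$, and have mass at most $\delta P$ per layer.

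Adding checks raises the lag by their total initial information. So every relaxation starts with lag at most $2\eta_j$ at each depth $j$. The next lemma shows that no avalanche follows.

**Lemma 4.** *At every moment, an active block of depth $j$ has lag at most $10L\eta_j$.*

*Proof.* Compare the start of the current relaxation with the given moment. Let $u_j$ be the value of $u$ for the active block of depth $j$, or $0$ if there is no such block.

The input $\mathsf w$ at depth $j$ changes only through the messages $\mathsf y(s)$ in the window at depth $j-1$. The message $\mathsf g$ changes only through $\bar{\mathsf e}$ at depth $j+1$. By part 4 of Lemma 3 and the contraction rule,
$$\Delta H(\mathsf w)\le2Pu_{j-1}+\xi,\qquad\Delta H(\mathsf g)\le2Pu_{j+1}/L+\xi.$$
Part 3 now gives
$$u_j\le4LP\,u_{j-1}+5L\eta_j+4\delta P^2u_{j+1}=\frac Q4u_{j-1}+5L\eta_j+\frac1{4Q}u_{j+1}.$$
So $t=\max_ju_j/\eta_j$ satisfies $t\le t/2+5L$, and $t\le10L$. The current lag at depth $j$ is at most $u_j$. ∎

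#### 3.2.3 Completing the Proof of Theorem 1

**Bounding the rate.** For an edge $e$ of the graph built so far, let $\mathsf x_e$ be the message from its variable. Let $\tilde{\mathsf y}_e$ and $\mathsf y_e$ be the stored and fresh messages from its check. Let $\mathsf p_v$ be the posterior of variable $v$, and let $\mathsf c_a$ be the $\boxtimes$-combination of all messages entering check $a$. Define
$$U=\sum_vH(\mathsf p_v)+\sum_eJ(\mathsf x_e,\tilde{\mathsf y}_e)+\sum_aI(\mathsf c_a),$$
where the sums are averaged according to density evolution.

Each term is linear in each message entering it. By (2.1) and (2.2),
$$dH(\mathsf p_v)=-\sum_{e\ni v}\sum_k\gamma_k(1-M_k(\mathsf x_e))\,dM_k(\tilde{\mathsf y}_e),\qquad dI(\mathsf c_a)=\sum_{e\ni a}\sum_k\gamma_kM_k(\mathsf y_e)\,dM_k(\mathsf x_e).$$
Adding the differential of the middle sum gives
$$dU=\sum_e\sum_k\gamma_k\big(M_k(\mathsf y_e)-M_k(\tilde{\mathsf y}_e)\big)\,dM_k(\mathsf x_e).\tag{3.4}$$

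An edge from a check to one of its gate bits contributes nothing to (3.4), because either its stored message is fresh or its $\mathsf x_e$ is constant. Edges inside finished blocks also have constant $\mathsf x_e$.

Now take a variable in a block of depth $j$. Each $M_k(\mathsf x(s))$ rises by at most $1$ over the whole procedure. By (2.4), Lemma 4 and (I1), its edges contribute in total at most
$$\sum_k\min\Big(\frac{10L\eta_j}k,\ 70DL\gamma_k\Big)\le20DL\eta_j.$$
For the last inequality, split the sum at $k=e^D$.

The only other changes in $U$ come from new nodes. A new bit adds $h$, and a new check adds its initial information. Per variable of a block, the initial information totals $\xi$ at depths below $d$, and at most $3DP/L+\xi$ at depth $d$.

At the end, (I2) gives $I(\mathsf c_a)\ge1-\xi$ for every check, so $U\ge(1-\xi)m$. If $n_j$ is the number of variables at depth $j$, we conclude that
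$$m\le hn+25DL\sum_jn_j\eta_j.$$

A block has at most $3D^2/\delta$ children, and each has at most $2\delta P/L$ times as many variables as its parent. Hence $n_j\le(6D^5/L)^jn$, and
$$\frac mn-h\le50DL\,(6D^5/L)^d=50\cdot6^dD^{13-7d}\,\varepsilon\le\varepsilon/2.$$

**Bounding the rounds.** An update of a block of depth $j$ lowers $\int H(\tilde{\mathsf y}_a)\,d\nu$ by more than $\eta_j$. By (I1), the block is updated at most $70DL\,Q^{d-j}$ times. There are at most $(3D^2/\delta)^j=(768D^{11}L)^j$ blocks of depth $j$. Each update, and each start of a block, takes at most $d+1$ steps. The total number of steps is therefore at most
$$L^{d+1}D^{O(d)}=\varepsilon^{-1}\cdot\varepsilon^{-2/(d-1)}D^{O(d)}.$$
By the choice of $d$, this is the first term in the theorem.

By (I2) and (2.3), Lemma 2 now applies. It supplies the second term, at a cost of $\varepsilon/4$ in rate. Ordinary parallel BP on the final graph does at least as well as our schedule, in which checks not yet added are simply silent. Finally, (I1) bounds the average variable degree by $O(DL)=\varepsilon^{-o(1)}$. ∎

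## 4 Work Near Capacity

We now count operations. If each variable keeps the sum of its incoming log-likelihood ratios, updating a check takes a number of operations proportional to its degree.

**Theorem 2.** *For every BMS channel of capacity $C\in(0,1)$ and every small $\varepsilon>0$, there is an LDPC ensemble of rate at least $C-\varepsilon$ on which BP reaches any bit error probability $\pi<1/4$ with*
$$O\Big(\frac1\varepsilon\log\frac1\varepsilon+\log\log\frac1\pi\Big)$$
*operations per bit. The schedule does not depend on the received word.*

*Proof.* For a large constant $c$, set
$$D=\lceil c\ln(1/\varepsilon)\rceil,\qquad\eta=\varepsilon/c,\qquad L=\lceil4D/\varepsilon\rceil,\qquad\rho=h+\varepsilon/2,\qquad\beta=e^{-hD/20}.$$
Place variables on $[0,L]$ as before, and checks of density $\rho$ on $[0,L+D]$. A check at $s$ contains a variable at $u$ with probability $1/N$ if $u<s<\lfloor u\rfloor+D$, and never otherwise. There are at most $h+3\varepsilon/4$ checks per bit, each of mean degree at most $D$.

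We analyze the graph with additional variables on $[L,L+D]$. Deleting them amounts to revealing them, which only improves the messages under a fixed schedule.

**The schedule.** Let $\Psi=\sum_k\sqrt k\,\gamma_kM_k$, so that $\Psi\le2M_1$. Call a position *stale* if $\sqrt\Psi$ of its fresh message exceeds $\sqrt\Psi$ of its stored message by more than $\eta$. In phase $b=0,\dots,L-1$, repeatedly update the stale positions in $[b,b+D]$ until they have measure at most $\eta$.

Each position is updated at most $2/\eta$ times in total. So every phase ends, and the work per bit is $O(D/\eta)$. By Lemma 2, it remains to prove by induction that $B(\mathsf x(s))\le\beta$ on $[b,b+1]$ after phase $b$.

**The end of a phase.** Shift $b$ to $0$. Checks beyond $D$ have never been updated. So $[0,D]$ is a triangular block with $\mathsf w=W$, except that its checks also contain earlier variables. By induction, these add at most $D\beta$ to the entropy of a fresh message. Let $\mathsf y(s)$ be the message without them, and put
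$$f(s)=1-M_1(\mathsf x(s)),\qquad p(s)=M_1(\mathsf y(s)).$$

At a position that is not stale, the fresh and stored values of $\Psi$ differ by at most $3\eta\sqrt p$. Also $1-M_k(\mathsf x)\le\min(1,kf)\le\sqrt{kf}$. At such a position, therefore,
$$J(\mathsf x,\mathsf y)-J(\mathsf x,\tilde{\mathsf y})\le D\beta+3\eta\sqrt{fp}.$$
Since $H(\mathsf y)\ge1-p$, Lemma 1 gives
$$H(\mathsf x(s))\ge\rho\,(1-p(s))-D^2\beta-\eta-3\eta\int_0^s\sqrt{fp}.\tag{4.1}$$

Let $s^*$ be the point where $p=1/2$, or $D$ if there is none. Positions before $s^*$ that are not stale have $I(\tilde{\mathsf y})\ge1/3$. By (2.5),
$$f(s)\le B(\mathsf x(s))\le e^{-h(s^*-s-\eta)/6}\qquad(s\le s^*).\tag{4.2}$$
If $s^*\ge D/2$, this completes the induction.

Suppose instead that $s^*<D/2$. By (4.2), $\int_0^{s^*}\sqrt f\le13/h$. Then (4.1) gives $H(\mathsf x(s^*))\ge h/3$. So $f\ge h^2/9$ beyond $s^*$, and there $p(s)\le e^{-h^2(s-s^*)/9}$. The whole integral in (4.1) is thus at most $31/h^2$. At $s=D$ we have $\mathsf x(D)=W$, so
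$$h\ge h+\varepsilon/2-e^{-h^2D/18}-D^2\beta-94\eta/h^2.$$
For large $c$ this is a contradiction. ∎

*Remark:* This ensemble depends on $W$ only through its capacity. Only the schedule is tailored to the channel.

## 5 A Lower Bound for Every Sparse Graph

The graphs of Section 3 are highly structured, so bounds for standard ensembles do not apply to them. We now show that no structure improves the exponent on the erasure channel.

Take any finite Tanner graph with $m$ checks, in which variable $v$ is erased with probability $p_v$. Untransmitted bits have $p_v=1$. Unroll the graph into its tree of non-backtracking walks, and erase the copies independently. Let $q_v(t)$ be the probability that an erased copy of $v$ is still unknown after $t$ rounds of peeling. This is also the probability in the original graph whenever the ball of radius $2t$ around $v$ is a tree.

**Theorem 3.** *For all $1\le T\le T'$,*
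$$m-\sum_vp_v(1-q_v(T'))\ \ge\ \frac1{3T}\sum_vp_v(1-p_v)(1-q_v(T))^2.$$

To interpret this, take locally tree-like codes with $n$ transmitted bits, erasure probability $p$, and design rate at least $1-p-\varepsilon$. The rate condition says that $m-\sum_vp_v\le\varepsilon n$. Suppose the number of unknown variables, divided by $n$, tends to zero as first $n\to\infty$ and then $T'\to\infty$. By the theorem and convexity, recovering even a fraction $\alpha$ of the erased transmitted bits takes
$$T\ge\frac{\alpha^2p(1-p)}{3\varepsilon}$$
rounds.

*Proof.* The left side of the theorem counts wasted checks. We find them by comparing two independent runs of the decoder.

For an edge $e=va$, delete $a$ from the tree. Let $X_e$ be the number of rounds until $v$ is known, and $Y_e$ the number of rounds until all other variables of $a$ are known. Number the edges at each node from $1$. At a check,
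$$Y_i=\max_{j\ne i}X_j,$$
with an empty maximum equal to $0$. At a variable, add an index $0$ for the channel, with $Y_0=-1$ if the bit is received and $Y_0=\infty$ otherwise. Then
$$X_i=1+\min_{j\ne i}Y_j.$$
This formula also defines $X_0$, and $q_v(t)=\Pr(X_0>t)$. The inputs at each node are independent.

Say that $a$ *fires* at $v$ if $Y_e<\min(X_e,T')$. A check fires at most once. Let $w_a$ be the probability that it does not fire. Let $N_v$ be the number of checks firing at $v$. This is the number of indices attaining $\min_jY_j$ if that minimum lies in $[0,T')$, and is $0$ otherwise. Put $w_v=E\max(N_v-1,0)$. Counting firings in two ways gives
$$\sum_aw_a+\sum_vw_v=m-\sum_vp_v(1-q_v(T')).\tag{5.1}$$

Let primes on $X$ and $Y$ denote an independent run, and define the events
$$E_e=\{Y_e=Y'_e<T',\ X_e\le Y_e<X'_e\},\qquad F_e=\{X_e=X'_e\le T',\ Y_e<X_e\le Y'_e\}.$$

**At a check,** we claim that $\sum_i\Pr(E_i)\le\sum_i\Pr(F_i)+3w_a$.

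On $E_i$, the index $i$ is the unique maximizer of $X'$, so these events are disjoint. Suppose $E_i$ occurs, with $t=Y_i$. The case that $a$ does not fire in the first run has total probability at most $w_a$. Otherwise $X$ has a unique maximizer $j\ne i$, and $X_j=t\ge1$. If $X'_j=t$, then $F_j$ occurs.

In the remaining case, take the least $k$ with $X'_k=t$, and exchange $X_k$ with $X'_k$. The new pair of inputs has the same probability as the old pair. Its first run has exactly two maximizers, $j$ and $k$, so $a$ does not fire. Each new pair arises from at most two old pairs. This case therefore has probability at most $2w_a$.

**At a variable,** we claim that $\sum_{i\ge0}\Pr(F_i)\le\sum_{i\ge1}\Pr(E_i)+2w_v$.

Let $N^*=N_v\mathbf 1[N_v\ge2]$, so that $EN^*\le2w_v$. Suppose $F_i$ occurs, and put $t=X_i-1$. Then $0\le t<T'$, $\min Y'=t$ and $Y_i\le t$.

If $Y_i=t$, then $i$ is one of at least two minimizers of $Y$. Summed over $i$, this case contributes at most $E[N^*;\,\min Y=\min Y']$.

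Otherwise $i$ is the unique minimizer of $Y$, which holds for at most one $i$. If some $j$ has $Y_j=Y'_j=t$, then $E_j$ occurs. If not, take the least $k$ with $Y_k=t$, and exchange $Y_k$ with $Y'_k$. The new second run has at least two minimizers, including $k$, and the new first run has a smaller minimum. The old pair is determined by the new pair and $k$. By symmetry between the runs, this case contributes at most $E[N^*;\,\min Y'<\min Y]$. The two contributions add up to at most $EN^*$, which proves the claim.

Now sum both claims over all nodes. The terms for actual edges cancel. So the sum of $\Pr(F_0)$ over all variables is at most three times (5.1). Finally, by Cauchy–Schwarz,
$$\Pr(F_0)=p_v(1-p_v)\sum_{t=1}^{T'}\Pr(X_0=t)^2\ge\frac{p_v(1-p_v)(1-q_v(T))^2}T.\qquad∎$$

## 6 Rounds as a Function of Space and Edge Size

We return to the setting of [JMT], where every key must be recovered. A *scheme* for $n$ keys is a distribution on subsets of $m$ cells, from which each key independently draws its edge. It *succeeds in $T$ rounds* if parallel peeling removes all edges within $T$ rounds with probability at least $1-1/\log n$.

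Given $\varepsilon$, call a scheme *locally tree-like* if the following holds in a sample of $2n$ edges. With probability at least $1-1/\log n$, the ball of radius $2/\varepsilon$ around a given edge in the incidence graph is a tree.

**Theorem 4.** *There is a constant $c$ such that the following holds for large $n$. Let $(\log n)^{-1/2}\le\varepsilon\le1/2$, and let $r\ge c\log(1/\varepsilon)$ be an integer. Among locally tree-like schemes with at most $(1+\varepsilon)n$ cells and mean edge size at most $r$, the least number of rounds needed to succeed is*
$$\Theta\Big(\frac1\varepsilon+\frac{\log\log n}{\log r}+\log^*n\Big).$$
*The last two terms are lower bounds for all schemes with this space and edge size.*

The proof is in Appendix A.

*Remark:* Apply the main table of that proof to the erased bits of a code, and finish with Lemma 2. This gives $O(1/\varepsilon+\log\log(1/\pi))$ rounds on the erasure channel, with $O(\log(1/\varepsilon))$ edges per bit. So on that channel Theorem 3 is tight up to a constant factor.

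## 7 Conclusion

We proved the work bound conjectured by Khandekar and McEliece on every BMS channel. We proved their round bound exactly for erasures, and up to a factor $\varepsilon^{-o(1)}$ in general. Three questions remain. Can this factor be removed, ideally by one ensemble that meets both bounds? Does Theorem 3 extend to graphs with many short cycles? How large must the block length be for the construction of Section 3 to follow its density evolution?

## A Proof of Theorem 4

### A.1 The Upper Bound

We use several tables, and each key chooses cells in all of them independently. Peeling all tables together is at least as fast as using them one after another, so we analyze them in turn.

We use the standard branching approximation, as in [JMT]. Suppose $N\le M$ keys each choose $K$ uniform cells in a table of size $M=n^{1-o(1)}$, where $K\le K_0$ may be random. Put
$$\Lambda(z)=\frac NM\,E[Kz^{K-1}],\qquad z_0=1,\qquad z_{t+1}=1-e^{-\Lambda(z_t)}.$$
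Explore $t$ levels from one or two keys. The number of cells seen has second moment $K_0^{O(t)}$. If $K_0^t=n^{o(1)}$, the exploration can therefore be coupled with independent Poisson trees, with failure probability $n^{-1+o(1)}$. So the number of keys left after $t$ rounds has mean at most $Nz_t+n^{o(1)}$ and variance at most $n^{1+o(1)}$.

**The main table.** We perturb the heavy-tailed degree distribution of [LMSS]. Take $\delta=\Theta(\varepsilon)$ sufficiently small, with $\delta\le\varepsilon/64$ and $1/\delta$ an integer. Put $\ell=\lfloor\frac12\log_2(1/\delta)\rfloor$ and
$$\Lambda(z)=\sum_{j=1}^{1/\delta^2}\frac{1-\delta\sqrt j}{j}\,z^j-\delta\big(1-(1-z)^\ell\big).$$
The coefficients are nonnegative, because $\delta2^\ell\le1/(2\ell)$. Direct summation gives $1-4\delta\le\int_0^1\Lambda\le1$ and $\Lambda(1)\le2\ln(1/\delta)$. So, up to rounding, $\Lambda$ is realized by a table of $n/\int_0^1\Lambda$ cells with mean edge size $O(\log(1/\delta))$.

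Let $u_t=1-z_t$. Then $u_1\ge\delta^2$. For $t\ge1$ we have $u_{t+1}=u_te^{g(z_t)}$, where
$$g(z)=\sum_{j\ge1}\min(1,\delta\sqrt j)\,\frac{z^j}j+\delta\big(1-(1-z)^\ell\big).$$
While $u_t\le1/2$, the terms with $j\le1/u_t$ give $g(z_t)\ge\delta/(6\sqrt{u_t})$. Hence $\sqrt{u_{t+1}}\ge\sqrt{u_t}+\delta/12$. Afterwards,
$$z_t-z_{t+1}\ge g(z_t)/2\ge\tfrac\delta4\min(1,\ell z_t).$$
Thus $z_t\le\delta^2$ after $O(1/\delta+\log(1/\delta)/(\delta\ell))=O(1/\delta)$ rounds. By Chebyshev's inequality, at most $2\delta^2n$ keys remain.

**The auxiliary tables.** We combine shrinking tables, as in [FLOS], with rapidly growing numbers of choices, as in parallel load balancing [LW]. Put $r'=\lfloor\min(r,\log n)/8\rfloor\ge3$. Let $r_1=2$ and $r_{j+1}=\min(2^{r_j},r')$, stopping at the first index $j^*$ with $r_{j^*}=r'$. Then $j^*=O(\log^*n)$ and $\sum_jr_j\le3r'$.

Table $j$ has $\lceil2^{-j}\delta n\rceil$ cells, and each key chooses $r_j$ of them. Put $n_j=2^{-j}\delta n/(8r_j)$, so that $n_1\ge2\delta^2n$. Suppose at most $n_j$ keys remain, with $j<j^*$. One round on table $j$ leaves at most $8^{-r_j}n_j\le n_{j+1}/2$ keys in expectation. Changing one choice changes this count by at most $3$. By Azuma's inequality, at most $n_{j+1}$ keys remain.

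In table $j^*$ we have $\Lambda(z)\le z^{r'-1}/8$. So $z_t\le1/n$ after $O(1+\log\log n/\log r')$ rounds. By Markov's inequality, at most $n^{1/4}$ keys then remain. A final table of $\lceil\delta n\rceil$ cells, with one choice per key, gives these keys distinct cells.

The total failure probability is $n^{-\Omega(1)}$. There are at most $(1+8\delta)n$ cells, and the mean edge size is at most $r$. Edge sizes and mean cell degrees are polylogarithmic in $n$, and $1/\varepsilon\le\sqrt{\log n}$. The same exploration bound therefore shows that the scheme is locally tree-like.

### A.2 The Lower Bounds

**The first term.** Suppose a locally tree-like scheme succeeds in $T\le1/\varepsilon$ rounds. Sample $2n$ edges, regard them as variables, and erase each with probability $(1-\varepsilon)/2$. Except with probability $e^{-\Omega(\varepsilon^2n)}$, at most $n$ are erased. Hence $q_v(T)$ has mean $O(1/\log n)$. Averaging Theorem 3 with $T'=T$ gives $O(\varepsilon n)\ge\Omega(n/T)$, so $T=\Omega(1/\varepsilon)$.

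**The other two terms.** We iterate the counting argument used for approximate membership filters [CFGMW]. Let $\mu$ be any scheme with mean edge size at most $r$, padded to $m=2n$ cells. Split the keys into batches of sizes $\lfloor n/2^{t+1}\rfloor$, for $t\ge0$.

Let $\mathcal F_0$ be the family of sets of at most $2r$ cells, so that $\mu(\mathcal F_0)\ge1/2$. Given $\mathcal F_t$, put
$$a_t=2^{t+4}/\mu(\mathcal F_t),\qquad N_t=\lceil m/a_t\rceil.$$
Let $S_t$ consist of the first $N_t$ edges of batch $t$ that lie in $\mathcal F_t$, and let $U_t$ be their union. Let $\mathcal F_{t+1}$ consist of the members of $\mathcal F_t$ contained in $U_t$.

While $a_t\le\sqrt n$, these $N_t$ edges exist with probability $1-e^{-\Omega(\sqrt n)}$. They are independent samples from $\mu$ conditioned on $\mathcal F_t$. Every cell of an edge in $S_{t+1}$ also lies in an edge of $S_t$. By induction, the edges of $S_t$ survive $t$ rounds.

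The set $U_t$ has at most $2rN_t$ cells. So it takes at most $b_t^{N_t}$ possible values, where
$$b_t=\min\big(2^{a_t},\,(ea_t)^{2r}\big).$$
Consider a fixed set that contains a conditioned sample with probability at most $1/(2b_t)$. It contains all $N_t$ samples with probability at most $(2b_t)^{-N_t}$. By a union bound, $\mu(\mathcal F_{t+1})\ge\mu(\mathcal F_t)/(2b_t)$, except with probability $2^{-N_t}$. As $a_t\ge16$, it follows that
$$a_0\le32,\qquad a_{t+1}\le4a_tb_t\le\min\big(4^{a_t},\,a_t^{5r}\big).$$
The first bound keeps $a_t\le\sqrt n$ for $\Omega(\log^*n)$ steps. The second does so for $\log\log n/\log(5r)-O(1)$ steps. With probability $1-o(1)$, some edge survives that many rounds. ∎

## References

- [AST] V. Aref, L. Schmalen, S. ten Brink. On the convergence speed of spatially coupled LDPC ensembles. Allerton, 2013.
- [CFGMW] L. Carter, R. Floyd, J. Gill, G. Markowsky, M. Wegman. Exact and approximate membership testers. STOC, 1978.
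- [DRTS] L. Dössel, L. Rasmussen, R. Thobaben, M. Skoglund. Anytime reliability of systematic LDPC convolutional codes. ICC, 2012.
- [EM] R. El-Khatib, N. Macris. The velocity of the propagating wave for spatially coupled systems with applications to LDPC codes. arXiv:1701.04318.
- [FLOS] N. Fleischhacker, K. G. Larsen, M. Obremski, M. Simkin. Invertible Bloom lookup tables with less memory and randomness. ESA, 2024.
- [GKM] M. Goodrich, R. Kitagawa, M. Mitzenmacher. Parallel peeling of invertible Bloom lookup tables in a constant number of rounds. SOFSEM, 2025.
- [GM] M. Goodrich, M. Mitzenmacher. Invertible Bloom lookup tables. Allerton, 2011.
- [GRY] V. Guruswami, A. Riazanov, M. Ye. Arıkan meets Shannon: polar codes with near-optimal convergence to channel capacity. STOC, 2020.
- [HPLFC] N. ul Hassan, A. Pusane, M. Lentmaier, G. Fettweis, D. Costello. Non-uniform windowed decoding schedules for spatially coupled codes. Globecom, 2013.
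- [ISUW] A. Iyengar, P. Siegel, R. Urbanke, J. Wolf. Windowed decoding of spatially coupled codes. arXiv:1106.0075.
- [JMT] J. Jiang, M. Mitzenmacher, J. Thaler. Parallel peeling algorithms. arXiv:1302.7014.
- [KM] A. Khandekar, R. McEliece. On the complexity of reliable communication on the erasure channel. ISIT, 2001.
- [KPW] J. Klausen, R. Pagh, S. Walzer. Stuffed IBLTs: optimal linear multiset sketches. arXiv:2609.17487.
- [KRI] S. Kudekar, T. Richardson, A. Iyengar. The effect of saturation on belief propagation decoding of LDPC codes. arXiv:1403.3678.
- [KRU] S. Kudekar, T. Richardson, R. Urbanke. Spatially coupled ensembles universally achieve capacity under belief propagation. arXiv:1201.2999.
- [KYMP] S. Kumar, A. Young, N. Macris, H. Pfister. Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels. IEEE Trans. Inf. Theory, 2014.
- [LMSS] M. Luby, M. Mitzenmacher, A. Shokrollahi, D. Spielman. Efficient erasure correcting codes. IEEE Trans. Inf. Theory, 2001.
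- [LW] C. Lenzen, R. Wattenhofer. Tight bounds for parallel randomized load balancing. STOC, 2011.
- [RU] T. Richardson, R. Urbanke. *Modern Coding Theory*. Cambridge University Press, 2008.
- [SG] A. Sahai, P. Grover. The price of certainty: "waterslide curves" and the gap to capacity. arXiv:0801.0352.
- [SW] I. Sason, G. Wiechman. Bounds on the number of iterations for turbo-like ensembles over the binary erasure channel. arXiv:0711.1056.
- [Wa] S. Walzer. Peeling close to the orientability threshold: spatial coupling in hashing-based data structures. SODA, 2021.
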